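\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\area}{Area}

\begin{document}

\title[Sharp thresholds for symmetric maximizers]{Sharp existence thresholds for symmetric metrics maximizing the first Laplace and Steklov eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let an arbitrary finite group act on a compact surface. We prove that the supremum of the normalized first eigenvalue over invariant metrics is attained whenever it is below $16\pi$ for the Laplacian, or below $4\pi$ for the Steklov problem. Both thresholds are sharp. In genus zero we prove that Steklov maximizers exist for every action. Hence every finite group action on a genus zero surface with boundary is realized by an embedded free boundary minimal surface in $\B^3$. The main step shows that every nontrivial equivariant surgery strictly increases the supremum, provided the minimal surfaces associated with the original maximizer are embedded.
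\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected surface, possibly nonorientable, on which a finite group $G$ acts smoothly and effectively. When $M$ is closed, put
$$
\Lambda_1^G(M):=\sup_g\lambda_1(M,g)\area(M,g),
$$
where $\lambda_1$ is the first nonzero Laplace eigenvalue and $g$ runs over the $G$-invariant metrics. When $\partial M\neq\emptyset$, use the first nonzero Steklov eigenvalue to define
$$
\Sigma_1^G(M):=\sup_g\sigma_1(M,g)\,\mathrm{Length}(\partial M,g).
$$
Following Nadirashvili~\cite{Nad} and Fraser--Schoen~\cite{FS}, maximizers correspond to branched minimal surfaces in spheres and to branched free boundary minimal surfaces in balls. Karpukhin, Kusner, McGrath and Stern~\cite{KKMS,KKMS2} showed that suitable groups force these surfaces to be embedded and of low codimension. In this way they realized every possible topological type in $\B^3$, and every nonorientable one in $\Sph^4$.

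This raises the question of which actions admit a maximizer. Within a conformal class one has the following result.

\begin{theorem}[{\cite{KKMS}; see also \cite[Theorems 1.2 and 1.5]{Vin}}]\label{conf.thm}
Fix a $G$-invariant conformal class $[g]$.
\begin{enumerate}
\item Let $M$ be closed. If the supremum over invariant metrics in $[g]$ exceeds $8\pi$, or if no point is fixed by all of $G$, then it is attained by $|d\Psi|_g^2\,g$ for a smooth nonconstant equivariant harmonic map $\Psi$ to a sphere.
\item Let $\partial M\ne\emptyset$. If this supremum exceeds $2\pi$, or if no point of $\partial M$ is fixed by all of $G$, then it is attained by a metric with boundary length element $|\partial_\nu\Psi|\,ds_g$, for a smooth nonconstant equivariant free boundary harmonic map $\Psi$ to a ball.
\end{enumerate}
\end{theorem}

The remaining difficulty is that the conformal classes of a maximizing sequence may degenerate. For closed surfaces and trivial $G$, this was excluded by Petrides~\cite{Pet2} and Karpukhin--Petrides--Stern~\cite{KPS}. With symmetry, existence has been established family by family: for many reflection groups in~\cite{KKMS}, and for several classes of actions on nonorientable surfaces in~\cite{KKMS2}. It can also fail, as~\cite{KKMS2} shows for the involutions called hyperelliptic there. The Steklov problem has remained open even in genus zero. The list of actions treated in~\cite{KKMS} is incomplete, and Chen and Osting~\cite[Remark 5.1]{CO} record pyramids, prisms and antiprisms without polar caps, and a chiral configuration as open cases.

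We prove two existence theorems in which the group and the action are arbitrary.

\begin{theorem}\label{lap.thm}
If $M$ is closed and $\Lambda_1^G(M)<16\pi$, then $\Lambda_1^G(M)$ is attained by a smooth metric, induced by an equivariant minimal embedding into a round sphere by first eigenfunctions.
\end{theorem}

\begin{theorem}\label{stek.thm}
Let $\partial M\neq\emptyset$. Suppose that $\Sigma_1^G(M)<4\pi$, or that $M$ is orientable of genus zero. Then $\Sigma_1^G(M)$ is attained by a smooth metric, induced by an equivariant free boundary minimal embedding into a Euclidean ball by first Steklov eigenfunctions.
\end{theorem}

Neither strict inequality can be relaxed. The hyperelliptic involutions of~\cite{KKMS2} show this for $16\pi$, and Section~\ref{sharp.sec} gives a similar example for $4\pi$.

As in~\cite{KKMS}, an involution $\tau$ of a closed surface is called a \emph{basic reflection} if it fixes a curve pointwise and $M/\tau$ is orientable of genus zero. Let $s(\tau)$ be the number of its isolated fixed points plus the number of its one-sided fixed circles. If $M$ is orientable, then $s(\tau)=0$.

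\begin{corollary}\label{main.cor}
\leavevmode
\begin{enumerate}
\item Every effective finite group action on a compact orientable genus zero surface with boundary is realized by isometries of $\B^3$ preserving an embedded free boundary minimal surface.
\item Let $M$ be closed, and let $G$ contain a basic reflection $\tau$ with $s(\tau)\le4$. Then $\Lambda_1^G(M)$ is attained by an equivariant minimal embedding of area less than $8\pi$. If $M$ is orientable, the target is $\Sph^3$.
\end{enumerate}
\end{corollary}

A maximizing sequence leads to a maximizer on a simpler surface $M_0$, from which $M$ is recovered by attaching pieces at finitely many points. We must show that this attachment increases the eigenvalue. The criterion in~\cite[Theorem 8.1]{KKMS} does so when no equivariant sphere-valued map by first eigenfunctions identifies the relevant attaching points. It is limited in two ways. It involves maps which need not be conformal, such as a circle factor of the Clifford torus. It also gives nothing for a piece attached at a single point. Without symmetry, Petrides~\cite{Pet2} reduced the question for handles to conformal maps, and Karpukhin--Petrides--Stern~\cite{KPS} used the differential of the map at the attaching point to treat cross-caps and short handles.

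We need both of these ideas for pieces of arbitrary topology, attached at points which the symmetry may not allow us to move. We show that every piece other than a disk contributes a quadratic form on the first eigenspace which has positive trace on conformal embeddings. A separation argument of the kind used in~\cite{Nad,FS} then gives a deformation of the metric which makes this form positive definite. The resulting test metrics can be estimated directly.

Above the thresholds, the proof shows that existence can fail only if $M_0$ carries a maximizing minimal surface with a branch point or a self-intersection. We do not determine for which actions it actually fails.

\section{Limits of maximizing sequences}

We treat both problems together. If $M$ is closed, let $S=M$ and let $\mu_g$ be the area measure. Otherwise let $S=\partial M$ and let $\mu_g$ be the boundary length measure. A \emph{weight} is a nonzero measure $\mu=\rho\mu_g$ with $0\le\rho\in L^\infty$. As in~\cite{Kok}, put
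$$
E(u)=\int_M|du|_g^2\,dv_g,\qquad V_\mu(u)=\min_{a\in\R}\int(u-a)^2d\mu,
$$
$$
\lambda_1(g,\mu)=\inf_{V_\mu(u)>0}\frac{E(u)}{V_\mu(u)},\qquad\bar\lambda_1(g,\mu)=\mu(M)\lambda_1(g,\mu).
$$
These depend only on $[g]$ and $\mu$. We write $\Lambda^G(M)$ for whichever of $\Lambda_1^G(M)$ and $\Sigma_1^G(M)$ applies, and $\Lambda^G(M,[g])$ for the supremum within $[g]$. The map $W^{1,2}(M)\to L^q(\mu_g)$ is compact for all $q<\infty$. Approximating $\rho$ in $L^2$ by smooth positive invariant functions therefore gives
\begin{equation}\label{weight.bd}
\bar\lambda_1(g,\mu)\le\Lambda^G(M,[g])
\end{equation}
for every invariant pair $(g,\mu)$. We call such a pair \emph{regular} if $\rho$ is smooth and positive on a dense subset of $S$. The maximizers in Theorem~\ref{conf.thm} are regular.

Let $M_0$ be another compact connected $G$-surface, which has boundary if and only if $M$ does. Let $P\subset M_0$ be finite and invariant. Let $D$ be an invariant union of disjoint coordinate disks about the points of $P$, with half-disks at boundary points. We call $M_0$ a \emph{reduction} of $M$ if there is an equivariant embedding
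$$
\iota\colon M_0\setminus D\to M,\qquad\iota^{-1}(\partial M)=\partial M_0\setminus D.
$$
The choice of disks is immaterial, by the uniqueness of equivariant tubular neighborhoods. Let $\Sigma$ be the closure of the complement of the image of $\iota$. We call its components \emph{pieces}. They are attached along circles or semicircles $\gamma_p$, $p\in P$. A piece is \emph{trivial} if it is a topological disk containing only one $\gamma_p$. Finite group actions on disks are conjugate to orthogonal ones, so if all pieces are trivial then $M_0$ is equivariantly diffeomorphic to $M$.

The next proposition is a version of the degeneration analysis in~\cite{Pet1} and~\cite{KKMS}. We include a proof in the form that we need.

\begin{proposition}\label{limit.prop}
There are a reduction $M_0$ of $M$ and a regular pair $(g,\mu)$ on $M_0$ with $\bar\lambda_1(g,\mu)\ge\Lambda^G(M)$.
\end{proposition}

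\begin{proof}
Let $g_j$ be a maximizing sequence, scaled so that $\mu_j=\mu_{g_j}$ has mass one. Take invariant metrics of constant curvature, with geodesic boundary, in the classes $[g_j]$. Normalize them as follows, working on the double if $\partial M\ne\emptyset$. In the flat case make the injectivity radius one, and otherwise make the curvature $\pm1$. In the hyperbolic case, also make an invariant conformal change in the collars of the short geodesics, turning their middle parts into flat cylinders or M\"obius bands of unit circumference.

By the collar lemma, the resulting metrics $h_j$ have uniformly bounded geometry. They consist of boundedly many regions of bounded diameter and boundedly many flat necks of bounded width. In particular $\area(B_r)\le Cr$ for $r\ge1$, and every ball $B_{4r}$ is covered by $C$ balls of radius $r$.

A cutoff which equals $1$ on $B_r(x)$ and $0$ outside $B_{2r}(x)$ can be chosen with energy at most $C/r$. Since $\lambda_1(g_j,\mu_j)$ is bounded away from zero, we obtain
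\begin{equation}\label{cut.bd}
\mu_j(B_r(x))\,\bigl(1-\mu_j(B_{2r}(x))\bigr)\le C/r.
\end{equation}
Let $r\in\{1,2,4,\dots\}$ be least such that some ball of radius $4r$ has mass greater than $\frac12$. If $r>1$, then all balls of radius $2r$ have mass at most $\frac12$, while some ball of radius $r$ has mass at least $1/(2C)$. Thus \eqref{cut.bd} bounds $r$. We obtain points $x_j$ and a fixed $r_0$ with $\mu_j(B_{r_0}(x_j))>\frac12$, and then
\begin{equation}\label{tight}
\mu_j(M\setminus B_{2r}(x_j))\le 2C/r\qquad\text{for }r\ge r_0.
\end{equation}
Since $\mu_j$ is invariant, the orbit of $x_j$ has diameter at most $2r_0$.

A subsequence of $(M,h_j,x_j)$ therefore converges smoothly, together with the actions, to a complete $G$-surface. The limit has boundary exactly when $M$ does, and its finitely many ends are flat half-cylinders or half-strips. It is thus conformal to $M_0\setminus P$ for a compact $G$-surface $(M_0,g)$ and a finite set $P$. Nearby actions of a finite group are conjugate by a map close to the identity~\cite{GK}. Hence the limit action is effective, and the embeddings $\iota_j$ of compact subsets of $M_0\setminus P$ which define the convergence may be taken equivariant. So $M_0$ is a reduction of $M$.

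Fix $\eta>0$. By \eqref{tight}, we can choose $D$ so small that the weights $\nu_j=\iota_j^*\mu_j|_{M_0\setminus D}$ have mass at least $1-\eta$ for large $j$. Given $u\in W^{1,2}(M_0)$, replace it in $D$ by its extension of least energy, and subtract its mean with respect to $dv_g$. On disks of half the radius, the new function is bounded by $C_DE(u)^{1/2}$. Multiplying by a logarithmic cutoff, independent of $u$, makes it vanish near $P$ and leaves its energy at most $(1+\eta)E(u)$. Transplant the result by $\iota_j$ and extend it by zero. For large $j$ this gives $U\in W^{1,2}(M)$ with
$$
E(U)\le(1+\eta)^2E(u),\qquad V_{\mu_j}(U)\ge V_{\nu_j}(u).
$$
Thus $\lambda_1(g_j,\mu_j)\le(1+\eta)^2\lambda_1(g,\nu_j)$. Using \eqref{weight.bd} and letting $j\to\infty$ and then $\eta\to0$, we find that $\Lambda^G(M)\le\Lambda^G(M_0,[g])$.

If Theorem~\ref{conf.thm} applies to $(M_0,[g])$, we are done. Otherwise $G$ fixes a point $x\in M_0$, lying on $\partial M_0$ in the Steklov case, and $\Lambda^G(M)$ is at most $8\pi$ or $2\pi$, respectively. A small invariant annulus or half-annulus about $x$ embeds equivariantly in $M$. It exhibits the round sphere or the flat disk, with an orthogonal action, as a reduction of $M$. These have $\bar\lambda_1=8\pi$ and $2\pi$, as required.
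\end{proof}

\section{Attaching symmetric pieces}

Let $(g,\mu)$ be a regular pair on $M_0$, with first eigenspace $\cE\subset C^\infty(M_0)$. A \emph{minimal eigenmap} is a weakly conformal map $\Phi=(\phi_1,\dots,\phi_n)$ with all $\phi_i\in\cE$ and $|\Phi|=1$ on $S$. It is a branched minimal immersion into $\Sph^{n-1}$ if $M_0$ is closed, and a branched free boundary minimal immersion into $\B^n$ otherwise. This section is devoted to the following inequality.

\begin{theorem}\label{gap.thm}
Let $M_0$ be a reduction of $M$, and let $(g,\mu)$ be a regular pair on $M_0$. Then
$$
\bar\lambda_1(g,\mu)\le\Lambda^G(M).
$$
The inequality is strict if some piece is nontrivial and every minimal eigenmap of $(g,\mu)$ is an embedding.
\end{theorem}

If every piece contains only one $\gamma_p$, we may and do assume that $P\cap\partial M_0=\emptyset$. To see this, let $p\in P\cap\partial M_0$. Its stabilizer is trivial or generated by a reflection. In the piece attached at $p$, take an invariant collar of the boundary component containing $\gamma_p$. This collar is equivariantly diffeomorphic to a half-disk from which a small disk, centered on the axis of symmetry, has been removed. Extending $\iota$ over it replaces $p$ by an interior point and does not change the topology of the piece.

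We now describe the conformal classes to be used. Choose disjoint conformal charts $z_p$ about the points of $P$, onto the disk or half-disk of radius $2$, which $G$ permutes by orthogonal maps. Let $D_r=\bigcup_p\{|z_p|<r\}$ and take $D=D_1$. Extend $\iota_*g$ to an invariant metric on $M$. For $R\ge2$, enlarge $\Sigma$ to
$$
\Sigma_R=\Sigma\cup\bigcup_{p\in P}\{1\le|z_p|\le R\},
$$
using half-annuli when $p\in\partial M_0$. Glue $\Sigma_R$ to $M_0\setminus D_\eps$ by $z_p\mapsto\eps z_p/R$. The result $M_{\eps,R}$ is equivariantly diffeomorphic to $M$ and carries a smooth invariant conformal structure.

Normalize $\mu(M_0)=1$ and write $\lambda=\lambda_1(g,\mu)$. For $U\in W^{1,2}(M_{\eps,R})$, let $u\in W^{1,2}(M_0)$ be the extension of $U|_{M_0\setminus D_\eps}$ with least energy. We always subtract a constant from $U$ so that $\int u\,d\mu=0$. On functions with this normalization, $\|u\|:=E(u)^{1/2}$ is equivalent to the $W^{1,2}$ norm. Decompose orthogonally
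$$
u=\phi+w,\qquad\phi\in\cE,\quad w\perp\cE.
$$
Since the spectrum is discrete,
\begin{equation}\label{coercive}
Q(u):=E(u)-\lambda\int u^2d\mu\ge c\|w\|^2.
\end{equation}

Below, $R$ and a second parameter $\delta\to0$ will be functions of $\eps$. We write $\err$ for any quantity with
$$
|\err|\le o(\delta)\|\phi\|^2+o(1)\|w\|^2\qquad\text{as }\eps\to0,
$$
uniformly in $U$. This includes terms of size $o(\delta^{1/2})\|\phi\|\|w\|$. For a quadratic form $\Gamma$ on $\cE$, write $\Gamma(\Phi)=\sum_i\Gamma(\phi_i)$.

\begin{proposition}\label{gain.prop}
Suppose that some piece is nontrivial. There is a $G$-invariant quadratic form $\Gamma$ on $\cE$, with $\Gamma(\Phi)>0$ for every embedded minimal eigenmap $\Phi$, for which the following holds. For suitable $R(\eps)$ and $\delta(\eps)$, there are invariant weights $\mu_\eps$ of mass one on $M_{\eps,R}$ such that
\begin{equation}\label{gain}
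E(U)-\lambda\int U^2d\mu_\eps\ge Q(u)+\delta\,\Gamma(\phi)+\err.
\end{equation}
Moreover $\mu_\eps\ge\frac12\mu$ on $M_0\setminus D_\eps$, and $\mu_\eps$ is supported there if $M$ is closed.
\end{proposition}

The form $\Gamma$ need not be positive definite. The next lemma corrects this.

\begin{lemma}\label{sep.lem}
Let $\Gamma$ be an invariant quadratic form on $\cE$ with $\Gamma(\Phi)>0$ for every minimal eigenmap $\Phi$. There are an invariant trace-free symmetric tensor $h$ and an invariant function $\psi$, both smooth and vanishing near $P$, such that $\int\psi\,d\mu=0$ and the form
$$
q(\phi):=\Gamma(\phi)+\int h(d\phi,d\phi)\,dv_g-\lambda\int\psi\phi^2d\mu
$$
is positive definite on $\cE$.
\end{lemma}

\begin{proof}
By averaging over $G$, it suffices to find $h$ and $\psi$ without the invariance requirement. The forms $q$ then fill an affine space through $\Gamma$. Suppose that it misses the open convex cone of positive definite forms. Then some nonzero linear functional is nonnegative on the cone, and equal to a nonpositive constant on the affine space. Being nonnegative on the cone, it has the form $q\mapsto q(\Phi)$ for a nonzero tuple $\Phi$ of elements of $\cE$.

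Independence of $h$ means that $\Phi$ is weakly conformal. Independence of $\psi$ means that $|\Phi|^2$ is constant on $S$, and this constant is positive since $\Phi\ne0$. So a multiple of $\Phi$ is a minimal eigenmap with $\Gamma(\Phi)\le0$, a contradiction.
\end{proof}

\begin{proof}[Proof of the strict inequality in Theorem~\ref{gap.thm}]
Apply Lemma~\ref{sep.lem} to the form from Proposition~\ref{gain.prop}. For small $\eps$, both $h$ and $\psi$ vanish on $D_{2\eps}$. On $M_0\setminus D_\eps$, replace the inverse metric $g^{-1}$ by $g^{-1}+\delta h$, and let $E'$ be the resulting energy on $M_{\eps,R}$. Let $\mu'=\mu_\eps+\delta\psi\mu$, which is an invariant weight of mass one. Since $h$ is trace-free,
\begin{align*}
E'(U)&=E(U)+\delta\int h(d\phi,d\phi)\,dv_g+\err,\\
\int U^2d\mu'&=\int U^2d\mu_\eps+\delta\int\psi\phi^2d\mu+\err.
\end{align*}
By \eqref{gain} and \eqref{coercive}, for small $\eps$ we have
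\begin{equation}\label{final}
E'(U)-\lambda V_{\mu'}(U)\ge c\|w\|^2+\delta q(\phi)+\err\ge c'\delta\|u\|^2.
\end{equation}
Let $U$ be a first eigenfunction of the new pair, shifted by a constant as above. If its eigenvalue were at most $\lambda$, then \eqref{final} would give $U=0$ on $M_0\setminus D_\eps$. In the closed case this gives $V_{\mu'}(U)=0$. In the Steklov case $U$ is harmonic, so $U\equiv0$. Both are impossible. Hence the eigenvalue exceeds $\lambda$, and \eqref{weight.bd} gives $\Lambda^G(M)>\lambda$.
\end{proof}

It remains to prove Proposition~\ref{gain.prop} and the non-strict inequality.

\subsection{Energy estimates for pieces with long ends}

Let $f=(f_p)_{p\in P}$ be boundary data on the curves $|z_p|=R$, viewed as functions of the angle $\theta$. Let $\cD_R(f)$ be the least energy of an extension of $f$ to $\Sigma_R$. Write $f_p=\bar f_p+\sum_{j\ge1}f_{p,j}$ for the Fourier expansion, using cosine series on semicircles. The least energy of an extension to disks and half-disks is
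$$
\cD(f)=\sum_p\sum_{j\ge1}j\int f_{p,j}^2\,d\theta.
$$
Write $p\sim p'$ if $\gamma_p$ and $\gamma_{p'}$ lie in the same piece. In the next lemma, the first term is the harmonic extension estimate of~\cite[Lemma 8.11]{KKMS}.

\begin{lemma}\label{log.lem}
There is $c>0$ such that, for all $R\ge2$,
$$
\cD_R(f)\ge(1-2R^{-2})\cD(f)+\frac{c}{\log R}\sum_{p\sim p'}(\bar f_p-\bar f_{p'})^2.
$$
\end{lemma}

\begin{proof}
On each annulus or half-annulus, the energy of an extension is the sum of the energies of its Fourier modes. Leaving the inner boundary values free, mode $j\ge1$ contributes at least
$$
j\tanh(j\log R)\int f_{p,j}^2\ge(1-2R^{-2})\,j\int f_{p,j}^2.
$$
Let $a_p$ be the mean of the extension over $\gamma_p$. The constant mode contributes at least $\pi(\bar f_p-a_p)^2/\log R$. By the Poincar\'e and trace inequalities, the energy on $\Sigma$ is at least $c\sum_{p\sim p'}(a_p-a_{p'})^2$. Adding these bounds proves the lemma.
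\end{proof}

For a piece attached at a single point, we need the term of order $R^{-2}$ exactly.

\begin{lemma}\label{dipole.lem}
Consider a piece whose entire boundary is one circle $\gamma_p$. There is a quadratic form $T_p$ on $\mathrm{span}\{\cos\theta,\sin\theta\}$ such that, for this piece,
\begin{equation}\label{dipole}
\cD_R(f)=\cD(f)+R^{-2}T_p(f_{p,1})+O(R^{-3})\cD(f).
\end{equation}
The number $t_p:=T_p(\cos\theta)+T_p(\sin\theta)$ is nonnegative, and it is positive unless the piece is a disk.
\end{lemma}

\begin{proof}
In this proof $\Sigma$ denotes the given piece. Work in the Hilbert space $W^{1/2,2}(\Sph^1)/\R$ with $\langle f,f\rangle=\cD(f)$. The least energy of an extension from $\gamma_p$ to $\Sigma$ is $\langle Af,f\rangle$ for a bounded operator $A\ge0$. Put $K=(A+1)^{-1}(A-1)$, so that $\|K\|\le1$. Let $N$ act on the $j$-th Fourier mode as multiplication by $j$. Put $K_R=R^{-N}KR^{-N}$, so that $\|K_R\|\le R^{-2}$.

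With $a=(1-K_R)^{-1}f$, consider the harmonic function
\begin{equation}\label{formula}
v=(r/R)^Na-r^{-N}KR^{-N}a,\qquad1\le r\le R.
\end{equation}
At $r=R$ it equals $f$. At $r=1$ we have $v=(1-K)R^{-N}a$ and $N^{-1}\partial_rv=(1+K)R^{-N}a$. Since $A(1-K)=1+K$, its normal derivative matches that of its harmonic extension into $\Sigma$. It is therefore the minimizing extension, and
$$
\cD_R(f)=\langle(1+K_R)(1-K_R)^{-1}f,f\rangle.
$$
This gives \eqref{dipole}, with $T_p=2\langle K\cdot,\cdot\rangle$.

Now let $v_R\colon\Sigma_R\to\mathbb C$ be harmonic with $v_R=z_p$ on $|z_p|=R$. By \eqref{dipole}, its energy is $2\pi R^2+t_p+O(R^{-1})$. By degree theory modulo $2$, its image contains the disk of radius $R$, so its Jacobian satisfies $\int|Jv_R|\ge\pi R^2$. Thus
\begin{equation}\label{defect}
0\le\int_{\Sigma_R}\bigl(|dv_R|^2-2|Jv_R|\bigr)\le t_p+O(R^{-1}),
\end{equation}
and $t_p\ge0$.

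By \eqref{formula}, as $R\to\infty$ the maps $v_R$ converge in $W^{1,2}_{\mathrm{loc}}$ to a harmonic map $v$ with $v=z_p+O(1)$ at infinity. Suppose $t_p=0$. The integrand in \eqref{defect} is pointwise nonnegative, so $|dv|^2=2|Jv|$ and $v$ is weakly conformal. A nonconstant weakly conformal harmonic map to $\mathbb C$ is locally either holomorphic or antiholomorphic. So there is an orientation for which $v$ is holomorphic. After adding the point at infinity, $v$ is a meromorphic function on a closed Riemann surface with a single simple pole. That surface is a sphere, and $\Sigma$ is a disk.
\end{proof}

\subsection{Proof of Proposition~\ref{gain.prop}}

Let $f_p(\theta)=u(\eps e^{i\theta})$ in the chart $z_p$, and split $f=f^\phi+f^w$ according to $u=\phi+w$. Let $e$ be the energy of $U$ on $\Sigma_R$. Then
\begin{equation}\label{split}
E(U)=E(u)+e-\cD(f),\qquad e\ge\cD_R(f).
\end{equation}
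Since $\cE$ is a finite-dimensional space of smooth functions,
\begin{equation}\label{trace.bd}
\cD(f^\phi)\le C\eps^2\|\phi\|^2,\qquad\cD(f^w)\le\|w\|^2.
\end{equation}
Integrating the radial derivative of the angular mean of $w$ gives
\begin{equation}\label{mean.bd}
|\bar f_p-\phi(p)|\le C\eps\|\phi\|+C|\log\eps|^{1/2}\|w\|.
\end{equation}

We first move the weight out of $D_\eps$. For each $p$, redistribute the $\mu$-mass of $\{|z_p|<\eps\}$ over $\{\eps<|z_p|<2\eps\}$ in proportion to $\mu_g$. The new weight is $\tilde\mu=\mu+\zeta\mu_g$, where $|\zeta|\le C$, the function $\zeta$ vanishes outside $D_{2\eps}$, and its integral near each $p$ is zero. Put $m=\mu_g(D_{2\eps})$. The oscillation of $\phi^2$ near $p$ is $O(\eps)\|\phi\|^2$, and $\|w\|_{L^{10}(\mu_g)}\le C\|w\|$. H\"older's inequality gives
$$
\Bigl|\int u^2\zeta\,d\mu_g\Bigr|\le C\bigl(\eps m\|\phi\|^2+m^{9/10}\|\phi\|\|w\|+m^{4/5}\|w\|^2\bigr).
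$$
We always have $m=O(\eps)$, and $m=O(\eps^2)$ if $P\cap\partial M_0=\emptyset$. Hence
\begin{equation}\label{mass.bd}
\int U^2d\tilde\mu=\int u^2d\mu+\err
\end{equation}
holds with $\delta=\eps^{3/2}$ in general, and with $\delta=\eps^{5/2}$ if $P\cap\partial M_0=\emptyset$.

Taking $R=1/\eps$, Lemma~\ref{log.lem} and \eqref{mass.bd} give
$$
E(U)\ge(1-o(1))\|u\|^2,\qquad V_{\tilde\mu}(U)\le(\lambda^{-1}+o(1))\|u\|^2.
$$
Together with \eqref{weight.bd}, this proves the non-strict inequality in Theorem~\ref{gap.thm}. For the proposition we distinguish three cases.

\smallskip
\emph{Case 1: some piece is attached at two or more points.} Take
$$
\delta=\eps^{3/2},\qquad\log R=1/\delta,\qquad\mu_\eps=\tilde\mu.
$$
By Lemma~\ref{log.lem}, \eqref{trace.bd} and \eqref{mean.bd}, we have $e-\cD(f)\ge\delta\Gamma(\phi)+\err$, where
$$
\Gamma(\phi)=\frac c2\sum_{p\sim p'}(\phi(p)-\phi(p'))^2.
$$
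Now \eqref{gain} follows from \eqref{split} and \eqref{mass.bd}. If $\Phi$ is injective, then $\Gamma(\Phi)>0$.

\smallskip
In the other two cases each piece is attached at one point, and $P\cap\partial M_0=\emptyset$.

\smallskip
\emph{Case 2: no piece meets $\partial M$.} Take
$$
R=\eps^{-1/4},\qquad\delta=\eps^2R^{-2}=\eps^{5/2},\qquad\mu_\eps=\tilde\mu.
$$
Write $z_p=x+iy$ and $\ell_p(\phi)=\phi_x(p)\cos\theta+\phi_y(p)\sin\theta$. Then $f^\phi_{p,1}=\eps\,\ell_p(\phi)+O(\eps^2)\|\phi\|$. Insert $f=f^\phi+f^w$ in \eqref{dipole} and use \eqref{trace.bd}. The mixed term is $O(R^{-1}\delta^{1/2})\|\phi\|\|w\|$, and the remaining errors are $O(R^{-1}\delta)\|\phi\|^2+O(R^{-2})\|w\|^2$. So $e-\cD(f)\ge\delta\Gamma(\phi)+\err$, where
$$
\Gamma(\phi)=\sum_pT_p(\ell_p(\phi)),
$$
and \eqref{gain} follows as before. If $\Phi$ is conformal, then $|\Phi_x|=|\Phi_y|$ and $\Phi_x\cdot\Phi_y=0$, so
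$$
\Gamma(\Phi)=\sum_pt_p\,|\Phi_x(p)|^2.
$$
Some piece is not a disk. By Lemma~\ref{dipole.lem}, this sum is positive when $\Phi$ is an immersion.

\smallskip
\emph{Case 3: some piece contains a component of $\partial M$.} Let $\sigma$ be the normalized length measure on $\Sigma\cap\partial M$, and let $s_p$ be its mass on the piece attached at $p$. Take
$$
\delta=\eps^{3/2},\qquad R=1/\eps,\qquad\mu_\eps=(1-\delta)\mu+\delta\sigma.
$$
On the piece attached at $p$, the estimates in the proof of Lemma~\ref{log.lem} give $\|U-\bar f_p\|_{L^2(\sigma)}^2\le C|\log\eps|\,e$. Combine this with \eqref{mean.bd} and the inequality $(a+b)^2\le(1+\delta^{1/4})a^2+2\delta^{-1/4}b^2$. The result is
$$
\delta\int U^2d\sigma\le\delta\sum_ps_p\phi(p)^2+o(1)\,e+\err.
$$
By Lemma~\ref{log.lem} and \eqref{trace.bd}, we have $(1-o(1))e\ge\cD(f)+\err$, because $\eps^2=o(\delta)$. Thus \eqref{gain} holds with
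$$
\Gamma(\phi)=\lambda\Bigl(\int\phi^2d\mu-\sum_ps_p\phi(p)^2\Bigr).
$$
For a minimal eigenmap, $\Gamma(\Phi)=\lambda\bigl(1-\sum_ps_p|\Phi(p)|^2\bigr)$. This is positive, since $\sum s_p=1$ and $|\Phi|<1$ in the interior by the strong maximum principle. \qed

\section{Embeddedness of minimal eigenmaps}

The thresholds enter only through the following known facts. The first is due to Li and Yau~\cite{LY}, and the second is its free boundary analog; see~\cite{Vol}. We recall the short proofs, which allow branch points.

\begin{lemma}\label{emb.lem}
A minimal eigenmap $\Phi$ of a regular pair $(g,\mu)$ on $M_0$ is an embedding in each of the following cases:
\begin{enumerate}
\item $M_0$ is closed and $\bar\lambda_1(g,\mu)<16\pi$;
\item $\partial M_0\neq\emptyset$ and $\bar\lambda_1(g,\mu)<4\pi$;
\item $\partial M_0\neq\emptyset$ and $M_0$ is orientable of genus zero.
\end{enumerate}
\end{lemma}

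\begin{proof}
Write $\mu=\rho\mu_g$ and $\lambda=\lambda_1(g,\mu)$. Let $k$ be the number of preimages of a point $y$, counted with branching multiplicity. We must show that $k\le1$.

(1) Since $|d\Phi|^2_g=\lambda\rho$, the induced metric has area $\bar\lambda_1/2$. In this metric, $v=1-\Phi\cdot y$ satisfies $\operatorname{div}\nabla v=2-2v$ and $|\nabla v|^2\le2v-v^2$. Hence $\operatorname{div}\nabla\log v\ge-1$ away from the zeros of $v$. Integrating, we get $4\pi k\le\bar\lambda_1/2$.

(2) By the Hopf lemma, $|\partial_\nu\Phi|=\lambda\rho>0$. So there are no boundary branch points, and the induced boundary length is $\bar\lambda_1$. The function
$$
v=\tfrac12\log|\Phi-y|^2+\tfrac12\log\bigl(1-2\Phi\cdot y+|\Phi|^2|y|^2\bigr)
$$
is subharmonic, because the logarithm of the distance to a point is subharmonic on a minimal surface. Its conormal derivative in the induced metric equals $1$ on $\partial M_0\setminus\Phi^{-1}(y)$. Each preimage of $y$ contributes a flux of $2\pi$ times its multiplicity; when $|y|=1$, note that $v=2\log|\Phi-y|$ and the flux is taken across a semicircle. Thus $2\pi k\le\bar\lambda_1$.

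(3) For the disk $\bar\lambda_1\le2\pi$ by Weinstock's inequality, and (2) applies. Otherwise we use~\cite[Proposition 8.1]{FS}: a branched free boundary minimal immersion by first Steklov eigenfunctions, of a genus zero surface with at least two boundary components, is an embedding into a three-dimensional ball.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorems~\ref{lap.thm} and~\ref{stek.thm}}

Take $M_0$ and $(g,\mu)$ from Proposition~\ref{limit.prop}. The non-strict inequality in Theorem~\ref{gap.thm} gives $\bar\lambda_1(g,\mu)=\Lambda^G(M)$. If $M$ is orientable of genus zero, then so is $M_0$. Under each of our hypotheses, Lemma~\ref{emb.lem} therefore shows that all minimal eigenmaps of $(g,\mu)$ are embeddings. By the strict inequality in Theorem~\ref{gap.thm}, every piece is trivial. We may thus identify $M_0$ with $M$.

At least one minimal eigenmap $\Phi$ exists. Otherwise Lemma~\ref{sep.lem} would apply with $\Gamma=0$ and $P=\emptyset$, and \eqref{final} would produce an invariant pair on $M$ with a larger normalized eigenvalue. Replacing $\Phi$ by $|G|^{-1/2}(\Phi\circ\gamma)_{\gamma\in G}$, and restricting the target to the span of the image, makes it equivariant. It is an embedding, so it induces a smooth invariant metric conformal to $g$. By the identities in the proof of Lemma~\ref{emb.lem}, the area measure or boundary length measure of this metric is a constant multiple of $\mu$. This metric is the required maximizer. \qed

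\subsection{Proof of Corollary~\ref{main.cor}}

For the disk, (1) is realized by a flat equatorial disk. In all other cases it follows from Theorem~\ref{stek.thm} and the result of~\cite{FS} quoted above.

For (2), we show that $\Lambda_1^{\langle\tau\rangle}(M)<16\pi$. Apply Proposition~\ref{limit.prop} to the group $\langle\tau\rangle$. The quotient $M_0/\tau$ is orientable of genus zero. If it has boundary, it embeds conformally in $\Sph^2$ with a complement of positive area. Balancing the resulting map by a M\"obius transformation, as in~\cite{Hersch}, gives $\bar\lambda_1(g,\mu)<16\pi$.

Otherwise $M_0$ is a branched double cover of the sphere. Each branch point outside $P$ is an isolated fixed point of $\tau$ in $M$. Each branch point in $P$ cuts off a part of $M/\tau$ around which the covering has nontrivial monodromy. That part contains the image of an isolated fixed point or of a one-sided fixed circle. These parts are disjoint, since $M/\tau$ is planar. So there are at most $s(\tau)\le4$ branch points, and $M_0$ is a sphere or a torus. Then $\bar\lambda_1(g,\mu)\le8\pi^2/\sqrt3<16\pi$ by~\cite{Hersch,Nad}.

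Thus $\Lambda_1^G(M)\le\Lambda_1^{\langle\tau\rangle}(M)<16\pi$, and Theorem~\ref{lap.thm} applies. Finally, it is shown in~\cite{KKMS} that an invariant maximizer on an orientable surface with a basic reflection is induced by an embedding into $\Sph^3$. \qed

\subsection{Sharpness of the thresholds}\label{sharp.sec}

Let $M_0$ be a branched double cover of the sphere or of the disk, with covering involution $\tau$. Remove two small interior disks exchanged by $\tau$, and identify their boundaries by $\tau$. This gives a surface $M$ with an involution, of which $M_0$ is a reduction. The quotient $M/\tau$ is the sphere or the disk with a hole, bounded by the image of a fixed circle. For any invariant metric, embed this quotient conformally in the sphere, or in the disk with $\partial M$ going to the unit circle, and balance by a M\"obius transformation. The hole has positive area, so the normalized eigenvalue is strictly less than $16\pi$ or $4\pi$, respectively.

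By Theorem~\ref{gap.thm}, it remains to find covers $M_0$ on which these values are reached. In the closed case one can take the Bolza surface~\cite{NS}; the resulting involution on $M$ is among the examples of~\cite{KKMS2}.

In the Steklov case, branch the unit disk at the points $\frac12e^{2\pi ij/n}$, $1\le j\le n$, and pull back the boundary measure, which then has mass $4\pi$. The first nonzero eigenvalue on even functions is $1$. Suppose that for arbitrarily large $n$ there is an odd eigenfunction with eigenvalue at most $1$. Its absolute value descends to a function $v_n$ on the disk, which we normalize so that $\int_{\Sph^1}v_n^2=1$ and $E(v_n)\le1$. By oddness, $v_n$ has a zero on every circle of radius less than $1/n$ about a branch point. The Poincar\'e and trace inequalities on the disks of radius $2/n$ about these points give $\int_{|z|=1/2}v_n^2\le C/n$. A weak limit therefore vanishes on $|z|=\frac12$, has unit norm on $\Sph^1$, and has energy at most $1$. But the least energy of such a function is $1/\log2>1$. So the normalized first eigenvalue of $M_0$ is $4\pi$ for large $n$. Hence $\Sigma_1^{\langle\tau\rangle}(M)=4\pi$, and this supremum is not attained.

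\end{document}
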